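# Homological mirror symmetry for toric Calabi–Yau orbifolds in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a nondegenerate Laurent polynomial with any full-dimensional Newton polytope. We prove that the wrapped Fukaya category of the affine variety $\{uv=f(z)\}$ is equivalent to the derived category of the mirror toric Calabi–Yau orbifold with a smooth divisor removed. When the polytope has an interior lattice point, the Lagrangian spheres generate exactly the complexes supported on the exceptional fibre. Explicit SYZ spheres correspond to the line bundles prescribed by their winding numbers. This extends Chan's theorem on $A_m$-resolutions to all dimensions and to the whole category.

## 1. Results

Let $n\ge1$ and let $P\subset\mathbb R^n$ be an $n$-dimensional lattice polytope. Let $f$ be a Laurent polynomial with Newton polytope $P$. We assume that $f$ is *nondegenerate*: for each face $\Gamma\subseteq P$, the truncation $f_\Gamma$ has no critical zero in $(\mathbb C^*)^n$. This is a nonempty Zariski open condition. Put
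$$Y_f=\{(u,v,z)\in\mathbb C^2\times(\mathbb C^*)^n: uv=f(z)\},$$
with its standard Liouville structure as an affine variety. Let $\mathcal W(Y_f)$ be its split-closed triangulated wrapped Fukaya category over $\mathbb C$. It is graded by $\frac{du}{u}\wedge\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n}$ and has trivial background class.

Let $\mathcal T$ be a regular triangulation of $P$ with lattice vertices. The cones over $\mathcal T\times\{1\}$ define a smooth toric Calabi–Yau Deligne–Mumford stack $X_{\mathcal T}$, which is a variety if $\mathcal T$ is unimodular. It is a crepant resolution of the affine toric variety $X_P$ of the cone over $P\times\{1\}$. Let $E_{\mathcal T}$ be the fibre over the torus-fixed point of $X_P$. Let $w$ be the character $(0,\dots,0,1)$, and put
$$X^\circ_{\mathcal T}=X_{\mathcal T}\setminus\{w=1\}.$$
This is the SYZ mirror of $Y_f$ [C, AAK].

### Previous results

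* For $n=1$, $X_P$ is an $A_m$-singularity. Chan [C] showed that the SYZ transform sends a sphere of winding number $k$ to $\mathcal O(-k)$ on an exceptional curve. He deduced that an $A_m$-chain of spheres generates a category equivalent to a subcategory of $D^b_{E_{\mathcal T}}(X^\circ_{\mathcal T})$, and proposed a higher-dimensional version in [C, §5]. The surface case, including the wrapped category, is now known [IUU, CU, HK].
* For $n=2$, Seidel [Se1] embedded the sheaves supported on the zero section of $K_S$ into the Fukaya category, for $S$ a toric del Pezzo surface. Chan, Pomerleano and Ueda treated the conifold and the orbifolds $[\mathbb C^3/G]$ [CPU1, CPU2]. Gross and Matessi [GM] constructed SYZ spheres and conjectured their mirrors.
* In all dimensions, the wrapped equivalence is known for the unimodular simplex, as one of the local models of Abouzaid–Sylvan and Gammage [AS, G].
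* The most general result I know is that of Fang, Sun and Zhou [FSZ] (May 2026). For $X_{\mathcal T}=K_S$ with $S$ a compact toric Fano orbifold, they identify $D^b(X^\circ_{\mathcal T})$ with microsheaves on the core of an abstract Weinstein thickening of a deformation retract of $Y_f$. They explicitly leave open the comparison with the Fukaya category of $Y_f$.

### New results

**Theorem A.** *For every $n$, every $P$, every nondegenerate $f$ and every regular triangulation $\mathcal T$, there is a quasi-equivalence*
$$\mathcal W(Y_f)\simeq D^b\mathrm{Coh}(X^\circ_{\mathcal T}).$$

Multiplying $f$ and $u$ by a monomial, we may move any lattice point of $P$ to $0$. Choose a regular *star* triangulation $\mathcal T_0$, meaning that every maximal simplex has $0$ as a vertex. One is obtained by giving $0$ height $0$ and the other vertices of $P$ generic heights near $1$.

Let $A$ be the set of nonzero vertices of $\mathcal T_0$, and $\Sigma$ the fan of cones over its simplices. Let $S$ be the toric stack with fan $\Sigma$ and ray generators $A$, and let $D_a$ be its toric divisors. Then $X_{\mathcal T_0}$ is the canonical bundle $\varpi:K_S\to S$, with zero section $\iota$. For $d\in\mathbb Z^A$ write $D_d=\sum d_aD_a$.

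**Theorem B.** *Suppose $0$ is in the interior of $P$. The equivalences of Theorem A can be chosen with the following properties.*

1. *For every $d\in\mathbb Z^A$, the Lagrangian sphere $L_d$ defined in (7.1) corresponds to $\iota_*\mathcal O_S(-D_d)$ on $X^\circ_{\mathcal T_0}$.*
2. *The triangulated category generated by all Lagrangian spheres in $Y_f$ is generated by the $L_d$. For every $\mathcal T$ it is carried onto $D^b_{E_{\mathcal T}}(X^\circ_{\mathcal T})$.*

The sphere $L_d$ has the shape proposed in [C, §5] and [GM]. It is a circle bundle over a Lagrangian section, collapsed where that section meets the discriminant. For $P=[-1,1]$, part 1 is Chan's winding number formula. I do not identify individual spheres with the compact divisors of a non-star triangulation, so the full conjecture of [GM] is not claimed.

The main new step is the computation of a Liouville core of $Y_f$ in §§3–5. We deform the monomials of $f$ until they Poisson commute, after which the Liouville flow can be analysed by hand. The answer is the skeleton of [RSTZ], as expected in [FSZ]. For hypersurfaces in tori, the analogous results are [GS, Z] on skeleta and [Sh] on spheres. Section 6 follows ideas of [GL, G, FSZ]. Mollified support functions appear in [GM, Ha].

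## 2. Quoted results

Let $T^n=\mathbb R^n/2\pi\mathbb Z^n$, with coordinates $(\theta,p)$ on $T^*T^n$, and write $\theta_a=\langle a,\theta\rangle$. We identify a cone with its set of ray generators when convenient. Put
$$\tau^\perp=\{\theta: e^{i\theta_a}=1\text{ for all }a\in\tau\},\qquad \Lambda=\bigcup_{\tau\in\Sigma}\tau^\perp\times\tau .$$
Call $\theta\in\tau^\perp$ *generic* if it lies in no $\sigma^\perp$ with $\sigma\supsetneq\tau$. All categories are dg or stable $\infty$-categories, and $(-)^c$ denotes compact objects.

**(F1) Sheaves and Fukaya categories** ([GPS2, §7], using [GPS1, NS]). Let $M$ be a real analytic manifold and $Y_0\subset S^*M$ a Liouville hypersurface whose core $\mathfrak c$ is subanalytic isotropic. Suppose each component of the smooth Lagrangian locus of $\mathfrak c$ has a *cocore*: a properly embedded conic Lagrangian disc meeting $\mathfrak c$ exactly once, transversally, in that component. Then, for the induced grading and orientation data,
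$$\mathcal W(Y_0)^{op}\simeq\mu sh_{\mathfrak c}(\mathfrak c)^c,$$
and each cocore goes to a corepresentative of the microstalk at its centre.

This is the embedded form of [GPS2, Theorem 1.4]. Only $\mathfrak c$ needs to be subanalytic. The proof embeds both sides in $\mathrm{Sh}_{\mathfrak c\sqcup\mathfrak c'}(M)^c$, where $\mathfrak c'$ is a small push-off by an analytic Reeb flow, which can be chosen transverse to $Y_0$.

**(F2) The coherent–constructible correspondence** [FLTZ, Ku], [GS, §7]. Let $i:D=\sum D_a\to S$ be the toric boundary. We normalise by the antipodal map of $T^n$, a line bundle twist and a shift where necessary.

* (a) There are equivalences $\mathrm{QCoh}(S)\simeq\mathrm{Sh}_\Lambda(T^n)$ and $\mathrm{IndCoh}(D)\simeq\mu sh_\Lambda(\Lambda\setminus T^n)$. Under them $i_*$ is the left adjoint of microlocalisation.
* (b) If $\Sigma$ is complete, $\mathcal O(D_d)$ corresponds to the proper pushforward $\mathcal P_d$ to $T^n$ of the Čech complex
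$$\bigoplus_{\dim\sigma=n}\mathbb C_{O(\sigma,d)}\to\bigoplus_{\dim\sigma=n-1}\mathbb C_{O(\sigma,d)}\to\dots\to\mathbb C_{\mathbb R^n}.$$
Here $O(\sigma,d)=\{x:\langle a,x\rangle<2\pi d_a\text{ for all }a\in\sigma\}$.
* (c) Let $\mathcal G\in D^b(S)$ and let $\sigma$ be an $n$-dimensional cone. The derived fibre of $\mathcal G$ at the corresponding fixed point has the same total dimension as the sum of its microstalks at the points $(\theta,p)$, $\theta\in\sigma^\perp$, for a fixed $p$ interior to $\sigma$.

**(F3) Microsheaves along a submanifold** ([KS, §4.4, Propositions 5.4.4 and 6.6.1]; a special case of the Künneth theorem in [KL]). Pushforward along $T^n\times\{0\}\subset T^n\times\mathbb R^2$ identifies the sheaf of categories $\mu sh_{\Lambda\times T_0^*\mathbb R^2}$ with the pullback of $\mu sh_\Lambda$ under the projection to $\Lambda$.

**(F4) Wall crossing** [Ka, BFK, HL]. Any two categories $D^b(X_{\mathcal T})$ and $D^b(X_{\mathcal T'})$ are related by a $\mathbb C[X_P]$-linear equivalence. Indeed, these stacks are GIT quotients of $\mathbb C^{P\cap\mathbb Z^n}$ by one diagonal subgroup of $SL$. The equivalence across a wall is given by restriction from a common window subcategory, so it is linear over the invariant ring.

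An object is supported on $\{h=0\}$ exactly when $h$ acts nilpotently on it. So the equivalences in (F4) preserve supports over $X_P$. They therefore descend to the quotients $D^b(X^\circ_{\mathcal T})$ and match the subcategories supported on $E_{\mathcal T}$. **It suffices to prove both theorems for $\mathcal T=\mathcal T_0$.**

## 3. Reduction to a tropical polynomial

A *potential* on a smooth affine variety will mean a smooth exhausting strictly plurisubharmonic function $\psi$ that is definable in the o-minimal structure $\mathbb R_{\exp}$. An example is the squared norm in an affine embedding. Write $d^c\psi=-d\psi\circ J$.

**Lemma 3.1.** *For $C\gg0$, the deformation class of the graded Liouville domain $(\{\psi\le C\},d^c\psi)\subset Y_f$ is independent of $\psi$, $C$ and $f$.*

*Proof.* Let $\psi_0,\psi_1$ be potentials. Suppose the critical points of the functions $(1-t)\psi_0+t\psi_1$, $t\in[0,1]$, are unbounded. Curve selection gives a definable curve of such points going to infinity. Along it both $\psi_i$ tend to infinity, so both eventually have positive derivative. This is a contradiction. Independence of $\psi$ and $C$ follows.

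To vary $f$ we argue as in [Se2, §4]. The Laurent polynomial $uv-f$ is nondegenerate. The cone $\sigma_0$ defining the toric variety $\mathbb C^2\times(\mathbb C^*)^n$ is a cone of the common refinement of its normal fan and the fan of orthants. Refine further to a smooth projective fan containing $\sigma_0$. In the resulting toric variety, the closure of $Y_f$ is transverse to all orbits.

Take a very ample polytope with $0$ in the relative interior of the face dual to $\sigma_0$. Let $\psi=\log\sum|\chi^m|^2$, summed over its lattice points. This is a potential. Near a boundary point of $\overline{Y_f}$ it has the form
$$-\sum k_j\log|t_j|^2+(\text{smooth}),\qquad k_j>0,$$
in local coordinates depending smoothly on $f$. Hence its critical points stay in a compact set along any compact path of nondegenerate polynomials. Such polynomials form a path connected set, and the volume form varies continuously. ∎

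Put $A_0=A\cup\{0\}$ and choose heights $\nu:A_0\to\mathbb R$ inducing $\mathcal T_0$, with $\nu(0)=0$. We now complete the fan.

If $0$ is interior to $P$, put $\hat A=A$ and $\hat\Sigma=\Sigma$. Otherwise let $a_*$ be a small negative multiple of an interior point of $P$. Take it so small that it satisfies the inequalities of all facets of $P$ not containing $0$. Put $\hat A=A\cup\{a_*\}$, and let $\hat\Sigma$ consist of $\Sigma$ and the cones $\tau+\mathbb R_{\ge0}a_*$ with $\tau\subset\partial|\Sigma|$. Since $-a_*$ is interior to the convex cone $|\Sigma|$, the fan $\hat\Sigma$ is complete and simplicial.

Write $\ell_a(x)=\langle a,x\rangle-\nu(a)$.

**Lemma 3.2.** *There are $\eta>0$ and a choice of $\nu(a_*)$ such that the following hold for all $x\in\mathbb R^n$.*

1. *For each face $\Gamma\subseteq P$, the set of $a\in A_0\cap\Gamma$ with $\ell_a(x)>\max_{A_0\cap\Gamma}\ell(x)-\eta$ is a simplex of $\mathcal T_0$.*
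2. *The set of $a\in\hat A$ with $\ell_a(x)>\max_{A_0}\ell(x)-\eta$ spans a cone of $\hat\Sigma$.*

*Proof.* (1) Suppose $I\subset A_0\cap\Gamma$ is not a simplex. Write its barycentre as a convex combination $\sum t_aa$ of the vertices of a simplex in $\Gamma$. By regularity, the average of $\nu$ over $I$ exceeds $\sum t_a\nu(a)$ by some $\eta_I>0$. So the average of $\ell_a(x)$ over $I$ is at most $\max_{A_0\cap\Gamma}\ell(x)-\eta_I$. Take $\eta$ smaller than all the $\eta_I$.

(2) Let $L=\max_{A_0}\ell(x)$, and let $I$ be the simplex given by (1) for $\Gamma=P$. We may assume $\ell_{a_*}(x)>L-\eta$, and we must show that $I$ lies in a facet through $0$.

If it does not, its barycentre $\bar a$ lies in no such facet. Then $(1-t)\bar a+ta_*\in P$ for some $t\in(0,1)$ depending only on $I$. On $P$ we have $\langle\cdot,x\rangle\le L+\max_{A_0}\nu$. Evaluating at that point gives
$$t\nu(a_*)+(1-t)\min_{A_0}\nu-\eta<\max_{A_0}\nu .$$
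This is false if $\nu(a_*)$ is large. ∎

Write $z=e^{\rho+i\theta}$. For $R\gg0$ put
$$\mu_a=e^{\langle a,\rho\rangle-R\nu(a)},\qquad \bar\mu=\max_{a\in A_0}\mu_a\ge1,\qquad \epsilon_R=e^{-\eta R}.$$
By Lemma 3.2(2),
$$\sigma(\rho)=\{a\in\hat A:\mu_a>\epsilon_R\bar\mu\}\quad\text{spans a cone of }\hat\Sigma .\tag{3.1}$$
In particular this set is linearly independent. From now on, the constants $C$ and those in $O(\cdot)$ depend only on $\hat A$ and $\hat\Sigma$.

Let $f_a=\mu_ae^{i\theta_a}$ for $a\in A_0$, and let $f^R=1-\sum_{a\in A}f_a$. Substitute $u,v=y_1\pm iy_2$ and put $Q(y)=y_1^2+y_2^2$. Then
$$Y_{f^R}=\Big\{\sum_{a\in A}f_a+Q(y)=1\Big\}.$$
Since $\hat A$ positively spans $\mathbb R^n$, the function $\Phi=\sum_{a\in\hat A}\mu_a+|y|^2$ is a potential.

**Lemma 3.3.** *For $R\gg0$, the polynomial $f^R$ is nondegenerate, and $\Phi|_{Y_{f^R}}$ has no critical value $\ge2$.*

*Proof.* A critical zero of $f^R_\Gamma$ gives a relation $\sum_{a\in A_0\cap\Gamma}\pm f_a\,(a,1)=0$. By Lemma 3.2(1), the terms exceeding $\epsilon_R$ times the largest have linearly independent vectors $(a,1)$. This is impossible for small $\epsilon_R$.

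Set $f_{a_*}=0$. At a critical point of $\Phi$ there is $\zeta\in\mathbb C$ with
$$\sum_{a\in\hat A}(\mu_a-\zeta f_a)\,a=0,\qquad \bar y=\zeta y .$$
By (3.1),
$$|\mu_a-\zeta f_a|\le C\epsilon_R\bar\mu(1+|\zeta|)\quad\text{for all }a\in\hat A.\tag{3.2}$$
If $y\neq0$, then $|\zeta|=1$. If $y=0$, then $\sum_Af_a=1$, so some $a\in A$ has $\mu_a\ge\bar\mu/|A|$. For this $a$, (3.2) gives $|\zeta|=1+O(\epsilon_R)$.

Sum (3.2) and use $|y|^2=\zeta Q(y)$. This gives $|\Phi-\zeta|\le C\epsilon_R\bar\mu$. On $Y_{f^R}$ we have $\Phi\ge1$, so $\bar\mu\le\Phi$. Hence $\Phi=1+O(\epsilon_R)$. ∎

The map $\rho\mapsto p=\sum_{\hat A}\mu_aa$ is the gradient of a superlinear function with positive definite Hessian, so it is a diffeomorphism of $\mathbb R^n$. With $y=\xi+iq$, the ambient space becomes $T^*T^n\times\mathbb C^2$ with
$$\lambda=d^c\Phi=p\,d\theta+2(\xi\,dq-q\,d\xi).$$
This form does not depend on $R$. Its Liouville field is $Z=p\partial_p+\frac12(\xi\partial_\xi+q\partial_q)$.

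## 4. Making the monomials commute

Every $p\in\mathbb R^n$ is uniquely $\sum_{\hat A}c_a(p)\,a$ with coefficients $c_a\ge0$ supported on a cone of $\hat\Sigma$. The functions $c_a$ are piecewise linear. Let $\mathcal K=\{\sum c_a\le4\}$.

For $b\in\hat A$, let $\partial_b$ be the derivative in $p$ in the direction $b$. For a basis $B\subset\hat A$ of $\mathbb R^n$, write $b=\sum_{a\in B}b^B_a\,a$, and put $b_a^B=0$ for $a\notin B$. Let $C_0=\max|b^B_a|$.

An *$\epsilon$-system* is a family of smooth functions $r_a(p)\ge0$, $a\in\hat A$, satisfying on $\mathcal K$
$$|r_a-c_a|\le\epsilon,\qquad|\partial_br_a|\le C_0,\qquad|c_b(\partial_br_a-\delta_{ab})|\le\epsilon .\tag{4.1}$$
The $\epsilon$-systems form a convex set. Define
$$F=\sum_{a\in A}r_ae^{i\theta_a}+Q(y),\qquad\Phi_r=\sum_{a\in\hat A}r_a+|y|^2,\qquad Y_r=\{p\in\mathcal K,\ F=1,\ \Phi_r\le2\}.$$

**Lemma 4.1.** *There is $\epsilon>0$ such that $(Y_r,\lambda)$ is a Liouville domain for every $\epsilon$-system $r$. All these domains are deformation equivalent.*

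*Proof.* Put $\omega=d\lambda$, and define $U,V$ by $\iota_U\omega=d\operatorname{Im}F$ and $\iota_V\omega=-d\operatorname{Re}F$. With sums over $A$,
$$\begin{aligned}
U:&\quad\dot p=\sum r_a\cos\theta_a\,a,&&\dot\theta=-\sum\sin\theta_a\nabla r_a,&&\dot y=\bar y/2,\\
V:&\quad\dot p=\sum r_a\sin\theta_a\,a,&&\dot\theta=\sum\cos\theta_a\nabla r_a,&&\dot y=i\bar y/2 .
\end{aligned}\tag{4.2}$$
We have $UF=N$ and $VF=iN$, where
$$N=\omega(U,V)=\sum_{a,b\in A}r_b\,\partial_br_a\cos(\theta_a-\theta_b)+|y|^2 .$$
By (4.1),
$$r_b\partial_br_a=\delta_{ab}r_a+O(\epsilon),\qquad Zr_a=\sum_bc_b\partial_br_a=r_a+O(\epsilon).$$
Thus $N=\sum_Ar_a+|y|^2+O(\epsilon)$. On $Y_r$ this lies between $1-O(\epsilon)$ and $2+O(\epsilon)$.

So $\{F=1\}$ is a smooth symplectic submanifold near $Y_r$, with symplectic normal bundle spanned by $U,V$. Its Liouville field is
$$Z_Y=Z-\alpha U-\beta V,\qquad\alpha+i\beta=ZF/N .\tag{4.3}$$
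Since $ZF=1+O(\epsilon)$, we have $\alpha=1/N+O(\epsilon)>0$ and $\beta=O(\epsilon)$. Also
$$Z\Phi_r=\Phi_r+O(\epsilon),\qquad U\Phi_r=\operatorname{Re}F+O(\epsilon),\qquad V\Phi_r=\operatorname{Im}F+O(\epsilon).$$
Hence $Z_Y\Phi_r\ge1-O(\epsilon)>0$ where $\Phi_r=2$. Finally, $Y_r$ is compact and avoids $\partial\mathcal K$. So it is a Liouville domain, and a linear path of systems gives a smooth proper family of such domains. ∎

Fix this $\epsilon$.

**Lemma 4.2.** *For $R\gg0$, the functions $\mu_a(p)$ form an $\epsilon$-system, and $Y_\mu=Y_{f^R}\cap\{\Phi\le2\}$.*

*Proof.* By (3.1), the point $p'=\sum_{a\in\sigma(\rho)}\mu_aa$ has $c_a(p')=\mu_a$ for $a\in\sigma(\rho)$ and $c_a(p')=0$ otherwise. We have $|p-p'|\le C\epsilon_R\bar\mu$, and the $c_a$ are Lipschitz. Therefore
$$|c_a(p)-\mu_a|\le C\epsilon_R\bar\mu .$$
This shows that $\Phi\le2$ implies $p\in\mathcal K$. It also shows that $\bar\mu\le5$ on $\mathcal K$, which gives the first condition in (4.1).

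The Jacobian of $\rho\mapsto p$ is $\mathsf H=\sum\mu_aaa^T$, so $\partial_b\mu_a=\mu_aa^T\mathsf H^{-1}b$. Expand the left side of
$$\det(\mathsf H+t\mu_aba^T)=\det\mathsf H\cdot(1+t\,\partial_b\mu_a)$$
by Cauchy–Binet. This gives the classical weighted least squares formula
$$\partial_b\mu_a=\sum_B\mathsf p_B\,b^B_a,\qquad\mathsf p_B=\frac{\det(B)^2\prod_{a'\in B}\mu_{a'}}{\det\mathsf H},\qquad\sum_B\mathsf p_B=1 .$$
So $|\partial_b\mu_a|\le C_0$.

If $b\in B$, then $b^B_a=\delta_{ab}$. It remains to prove that $\mu_b\mathsf p_B=O(\epsilon_R)$ on $\mathcal K$ when $b\notin B$. This is clear if $b\notin\sigma(\rho)$. If $b\in\sigma(\rho)$, linear independence of $\sigma(\rho)$ gives some $b'\in B\setminus\sigma(\rho)$ with $b^B_{b'}\ne0$. Replacing $b'$ by $b$ yields a basis $B'$, and
$$\mu_b\mathsf p_B\le C\mu_{b'}\mathsf p_{B'}=O(\epsilon_R).\qquad∎$$

We now construct a better system. Choose $0<\kappa_0\ll\delta\ll\epsilon$, with $\delta<1/(12n)$. Let $\chi$ be a smooth probability density that is positive exactly on the open unit ball, and put $\chi_\kappa(p)=\kappa^{-n}\chi(p/\kappa)$. Let $g$ be a smooth convex function that vanishes exactly on $(-\infty,\delta]$ and equals $s-2\delta$ for $s\ge3\delta$. **From now on,**
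$$s_a=c_a*\chi_{\kappa_0},\qquad r_a=g(s_a),\qquad Y=Y_r .$$

**Lemma 4.3.** *These functions form an $\epsilon$-system. They satisfy the following on all of $\mathbb R^n$.*

1. *If $r_b(p)>0$, then $c_b>0$ on the $\kappa_0$-ball about $p$.*
2. *$r_b\,\partial_br_a=\delta_{ab}\,r_a\,g'(s_a)$.*
3. *$Zr_a\ge r_a/2$, and $\nabla r_a=0$ wherever $r_a=0$.*

*Proof.* We have $|s_a-c_a|\le C\kappa_0$. This gives (1), and also $r_a=c_a+O(\delta)$.

On $\{c_b>0\}$ we have $c_a(p+tb)=c_a(p)+t\delta_{ab}$ for small $t$. Hence
$$\partial_bs_a=\delta_{ab}\quad\text{wherever }c_b>C\kappa_0 .\tag{4.4}$$
This gives (2).

Almost everywhere, $\partial_bc_a$ is one of the numbers $b_a^B$. So $|\partial_bs_a|\le C_0$, and $0\le g'\le1$ gives $|\partial_br_a|\le C_0$. Where $c_b\ge4\delta$ we have $\partial_br_a=\delta_{ab}$. This proves (4.1).

By (4.4), $Zs_a=\sum_bc_b\partial_bs_a=s_a+O(\kappa_0)$. This is at least $s_a/2$ where $s_a\ge\delta$. Convexity gives $sg'(s)\ge g(s)$, so $Zr_a\ge r_a/2$. Finally, a zero of $r_a$ is a minimum. ∎

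Lemmas 3.1, 3.3 and 4.1–4.3 show that **$Y_f$ is Liouville deformation equivalent to $Y$.** Throughout the deformation, the normal bundle is trivialised by $dF$, and the ambient tangent bundle is polarised by the trivial bundle spanned by $\partial_p,\partial_\xi$. This stable polarisation induces the grading and background class fixed in §1.

## 5. The core and the cocores

Put $G(p,\xi)=\sum_{\hat A}r_a(p)+|\xi|^2$. By Lemma 4.3(3), each ray from the origin of $\mathbb R^n\times\mathbb R^2$ meets $\{G=1\}$ exactly once, transversally. So $\{G=1\}$ is a smooth $(n+1)$-sphere.

**Proposition 5.1.** *The core of $Y$ is*
$$\mathfrak c=\{(\theta,p)\in\Lambda,\ q=0,\ G(p,\xi)=1\}.$$

*Proof.* Put $I_a=r_a\sin\theta_a$ for $a\in A$, and $I_0=\operatorname{Im}Q$. On $Y$ we have $\sum_{j\in A_0}I_j=0$. By (4.2) and Lemma 4.3, at each point
$$UI_j=0,\qquad VI_j=\mathsf n_j\ge0,\qquad ZI_j=\mathsf w_jI_j\ \text{ for some }\mathsf w_j\ge\tfrac12 .$$
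Here $\mathsf n_a=r_ag'(s_a)$ and $\mathsf n_0=|y|^2$. Along a trajectory of $Z_Y$ we therefore have
$$\dot I_j=\mathsf w_jI_j-\beta\mathsf n_j .$$

Consider the Lipschitz function
$$\mathcal J=\sum_j\max(I_j,0)=\sum_j\max(-I_j,0).$$
At almost every time all the summands are differentiable, with derivative zero where $I_j=0$. Use the first expression when $\beta\le0$ and the second when $\beta\ge0$. In both cases $\dot{\mathcal J}\ge\mathcal J/2$. Hence all $I_j$ vanish on any trajectory that stays in $Y$ for all positive time.

At a point where all $I_j$ vanish, $\beta=N^{-1}\sum\mathsf w_jI_j=0$. Also $\sin\theta_a\nabla r_a=0$ for all $a\in A$. So at such a point $Z_Y$ is given by
$$\dot\theta=0,\qquad\dot p=p-\alpha\sum_{a\in A}r_a\cos\theta_a\,a,\qquad\dot\xi=\tfrac{1-\alpha}2\,\xi,\qquad\dot q=\tfrac{1+\alpha}2\,q .\tag{5.1}$$
Since $\alpha>0$, we get $q=0$ on the core.

By Lemma 4.3(1), $\dot p$ lies in the span of the smallest cone containing $p$. Thus along a trajectory in the core,
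$$\dot c_a=c_a-\alpha r_a\cos\theta_a\quad(a\in A),\qquad\dot c_{a_*}=c_{a_*}.$$
Boundedness forces $c_{a_*}=0$. Suppose $e^{i\theta_a}\ne1$. This persists along the trajectory, and $I_a=0$ gives $r_a\cos\theta_a\le0$. So $\dot c_a\ge c_a$, which forces $c_a=0$. Hence $(\theta,p)\in\Lambda$, and then $G=F=1$. The core is therefore contained in $\mathfrak c$.

Conversely, $\mathfrak c$ is a compact subset of $Y\cap\{\Phi_r=1\}$ on which all $I_j$ vanish. It is the union of the Lagrangian submanifolds
$$\mathfrak c_\tau=\tau^\perp\times\{(p,\xi)\in\tau^\circ\times\mathbb R^2:G=1\},\qquad\tau\in\Sigma,$$
where $\tau^\circ$ is the relative interior. By (5.1), $Z_Y$ is tangent to each $\mathfrak c_\tau$. A trajectory could leave $\mathfrak c_\tau$ only by reaching some $\mathfrak c_{\tau'}$ with $\tau'\subsetneq\tau$. By induction on $\dim\tau$, every $\mathfrak c_\tau$ is invariant in both time directions. ∎

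At a point of $\mathfrak c_\tau$ with $\theta$ generic, $\mathfrak c$ is smooth and coincides locally with $\mathfrak c_\tau$. The remaining points form a closed set of dimension at most $n$.

**Proposition 5.2.** *For every $\tau\in\Sigma$ and every generic $\theta\in\tau^\perp$, there is a cocore $\Delta_{\tau,\theta}$ centred at a point $(\theta,p_\tau,\xi_\tau)\in\mathfrak c_\tau$.*

*Proof.* We first find a zero $x$ of $Z_Y$ at which the eigenvalues along $\mathfrak c$ are $\le0$. If $\tau=0$, then $\alpha=1$ on $\mathfrak c_\tau$, and $Z_Y$ vanishes identically there.

Let $\tau\neq0$, and consider the part of $\mathfrak c_\tau$ where $c_a>4\delta$ for all $a\in\tau$. By (4.4), $r_a=c_a-\gamma_a$ there for $a\in\tau$, with constants $\gamma_a\in(\delta,3\delta)$. The other $r_a$ vanish. Put $\gamma=\sum\gamma_a$. Then $N=1$ and $\alpha=ZF=1+\gamma$, so (5.1) reads
$$\dot\theta=0,\qquad\dot c_a=-\gamma c_a+(1+\gamma)\gamma_a,\qquad\dot\xi=-\gamma\xi/2 .$$
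The required zero is $\xi=0$, $c_a=(1+\gamma)\gamma_a/\gamma$. It lies in the region considered, since these values exceed $1/(3n)>4\delta$.

At a zero of a Liouville field, $DZ_Y-\frac12$ is infinitesimally symplectic. Since $T_x\mathfrak c$ is an invariant Lagrangian subspace, the other $n+1$ eigenvalues are $\ge1$. Let $\Delta$ be the corresponding strong unstable manifold. It is an $(n+1)$-disc transverse to $\mathfrak c$ at $x$.

Let $\phi_t$ be the Liouville flow and $v$ a tangent vector to $\Delta$. Since $\lambda|_Y$ vanishes at $x$,
$$\lambda(v)=e^t\lambda(d\phi_{-t}v)=O(e^te^{-3t/4}e^{-3t/4})\longrightarrow0 .$$
So $\Delta$ is a conic Lagrangian. Near $x$ it meets $\mathfrak c$ only at $x$, and by invariance this holds globally. A small sphere about $x$ in $\Delta$ is compact and misses the core, so it flows uniformly to infinity. Hence $\Delta$ is properly embedded in the completion. ∎

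The second factor of $\mathfrak c_\tau$ is connected. So every component of the smooth locus of $\mathfrak c$ has a cocore.

**Lemma 5.3.** *Let $M=T^n\times\mathbb R^2$. After shrinking by the Liouville flow, $Y$ embeds as a Liouville hypersurface in $S^*M$ with core $\partial_\infty(\Lambda\times T_0^*\mathbb R^2)$. The embedding respects the stable polarisations.*

*Proof.* Regard the ambient space as $T^*M$, with base coordinates $(\theta,q)$ and fibre coordinates $(p,4\xi)$. Then $\lambda=\lambda_{can}-dI_0$.

The Euler field $Z_{can}=p\partial_p+\xi\partial_\xi$ satisfies $Z_{can}\operatorname{Re}F\ge\frac12$ on $\mathfrak c$. So the radial projection $j_0$ from $Y$ to $S^*M$ is defined and immersive near $\mathfrak c$. It maps $\mathfrak c$ bijectively onto $\partial_\infty(\Lambda\times T_0^*\mathbb R^2)$, so it is an embedding near $\mathfrak c$.

Choose a contact form $\lambda_\infty$ on $S^*M$ with $j_0^*\lambda_\infty=\lambda_{can}|_Y$ near $\mathfrak c$. Define $j(x)$ by applying its Reeb flow to $j_0(x)$ for time $-I_0(x)$. Then $j^*\lambda_\infty=\lambda|_Y$, so $j$ is an immersion. It agrees with $j_0$ on $\mathfrak c$, so it embeds a neighbourhood of $\mathfrak c$. That neighbourhood contains a shrunken copy of $Y$.

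Scaling the flow time to zero compares the polarisations. For $j_0$ the normal direction is framed by $Z_{can}$. This framing is homotopic to the one given by $dF$, because $\operatorname{Re}(Z_{can}F)>0$. ∎

## 6. Proof of Theorem A

By §5 and (F1), $\mathcal W(Y_f)^{op}\simeq\mathcal C^c$, where $\mathcal C$ is the category of microsheaves on $\Lambda\times T_0^*\mathbb R^2$ minus the zero section. Cover this set by
$$\Lambda\times(\mathbb R^2\setminus0)\qquad\text{and}\qquad(\Lambda\setminus T^n)\times\mathbb R^2 .$$
Put $\mathcal A=\mathrm{QCoh}(S)$ and $\mathcal B=\mathrm{IndCoh}(D)$. By (F2a), (F3) and the sheaf property,
$$\mathcal C\simeq\mathcal A^{S^1}\times_{\mathcal B^{S^1}}\mathcal B .\tag{6.1}$$
Here $\mathcal A^{S^1}$ is the category of objects with an automorphism. The functor $\mathcal A\to\mathcal B$ is $i^!$, and $\mathcal B\to\mathcal B^{S^1}$ equips an object with its identity.

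Write the automorphism as $1-x$. Then $\mathcal C$ is the full subcategory of
$$\mathcal C'=\mathrm{End}(\mathcal A)\times_{\mathrm{End}(\mathcal B)}\mathcal B$$
on which $1-x$ is invertible. Here $\mathrm{End}$ denotes the category of objects with an endomorphism $x$, and $\mathcal B$ maps in by $x=0$.

For an $\mathcal A$-bimodule $\mathcal H$, let $\mathcal A[\mathcal H]$ be the category of pairs $(\mathcal G,h)$, where $h$ is a point of the space underlying $\mathcal H(\mathcal G,\mathcal G)$. Its morphism complexes are the fibres of
$$\mathrm{Hom}(\mathcal G,\mathcal G')\to\mathcal H(\mathcal G,\mathcal G'),\qquad\varphi\mapsto\varphi h-h'\varphi .$$
This construction preserves homotopy pullbacks in $\mathcal H$, since it does so on spaces of objects and on morphism complexes. Now
$$\mathrm{End}(\mathcal A)=\mathcal A[\mathrm{Hom}],\qquad\mathcal A\times_{\mathcal B}\mathrm{End}(\mathcal B)=\mathcal A[\mathrm{Hom}(i^!-,i^!-)],\qquad\mathcal A=\mathcal A[0].$$
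The category $\mathcal C'$ is the pullback of the first and third over the second. So $\mathcal C'=\mathcal A[\mathcal H]$ with
$$\mathcal H(\mathcal G,\mathcal G')=\mathrm{fib}\big(\mathrm{Hom}(\mathcal G,\mathcal G')\to\mathrm{Hom}(i_*i^!\mathcal G,\mathcal G')\big).$$

There is a natural triangle $i_*i^!\mathcal G\to\mathcal G\xrightarrow{s_D}\mathcal G(D)$, where $s_D$ is the section defining $D$. Hence $\mathcal H(\mathcal G,\mathcal G')=\mathrm{Hom}(\mathcal G(D),\mathcal G')$. So $\mathcal C'$ is the category of pairs $(\mathcal G,\ t:\mathcal G(D)\to\mathcal G)$, with $x=t\circ s_D$.

These pairs are the modules over the free algebra $\bigoplus_{k\ge0}\mathcal O(kD)=\varpi_*\mathcal O_{K_S}$. Thus $\mathcal C'\simeq\mathrm{QCoh}(K_S)$, and $x$ is multiplication by $w$. Requiring $1-x$ to be invertible gives $\mathcal C\simeq\mathrm{QCoh}(X^\circ_{\mathcal T_0})$. Under this equivalence the projection $\mathcal C\to\mathcal A$ is $\varpi_*$.

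Taking compact objects, we obtain an equivalence
$$\mathcal M:\mathcal W(Y_f)^{op}\xrightarrow{\ \sim\ }D^b\mathrm{Coh}(X^\circ_{\mathcal T_0}).$$
Compose it with the duality $\mathbb D=R\mathcal Hom(-,\varpi^*K_S^{-1})[1]$. Together with (F4), this proves Theorem A. ∎

## 7. Proof of Theorem B

Now $0$ is interior to $P$. So $\hat A=A$, the stack $S$ is proper, and $E_{\mathcal T_0}=\iota(S)$ as a set.

By (F1) and §6, a closed exact Lagrangian brane $L$ satisfies
$$HF^*(L,\Delta_{\tau,\theta})\cong\text{microstalk of }\varpi_*\mathcal M(L)\text{ at }(\theta,p_\tau).\tag{$*$}$$
Here we use (F2a), and we fix the gradings of the cocores so that no shift appears.

### The spheres

For $d\in\mathbb Z^A$ put $c_d=\sum d_ac_a$. For $0<\kappa\le\kappa_0$ put $s_d=c_d*\chi_\kappa$, and define
$$\tilde L_d=\{\theta=2\pi\nabla s_d(p),\ q=0\},\qquad L_d=\tilde L_d\cap\{G(p,\xi)=1\}.\tag{7.1}$$
Where $r_a>0$, Lemma 4.3(1) gives $\partial_as_d=d_a$, so $e^{i\theta_a}=1$ on $\tilde L_d$. Hence $F=G$ on the Lagrangian $\tilde L_d$, and $L_d$ is an embedded Lagrangian $(n+1)$-sphere in $Y$. Changing $\kappa$ moves it by a Lagrangian isotopy, which is Hamiltonian because $n+1\ge2$.

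The phase of a Lagrangian plane $\ell\subset TY$ is that of the ambient plane $\ell\oplus\mathbb RU$, in the complex coordinates $p+i\theta$, $\xi+iq$. Since $\operatorname{Im}F=0$ on $\tilde L_d$, we have $T\tilde L_d=TL_d\oplus\mathbb RU$. So we may grade $L_d$ by the phase
$$\operatorname{tr}\arctan(2\pi\operatorname{Hess}s_d).\tag{7.2}$$

For a maximal cone $\sigma$, let $m_\sigma(d)\in\mathbb Q^n$ be the slope of $c_d$ on $\sigma$. For a wall $\tau=\sigma\cap\sigma'$, let $v$ be its primitive integral normal that is positive on $\sigma'$. Define the *winding number* $k_\tau(d)\in\mathbb Q$ by
$$m_{\sigma'}(d)-m_\sigma(d)=k_\tau(d)\,v .$$
When $S$ is a variety, this is the degree of $D_d$ on the invariant curve of $\tau$. For generic $\theta\in\tau^\perp$ put
$$n_\tau(d,\theta)=\#\{t\in(0,1):2\pi\big(m_\sigma(d)+t\,k_\tau(d)\,v\big)=\theta\text{ in }T^n\}.$$
The integral of $n_\tau(d,\cdot)$ over $\tau^\perp$ is a fixed positive multiple of $|k_\tau(d)|$.

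**Lemma 7.1.** *Let $H(d)$ denote either $HF^*(L_d,\Delta_{\tau,\theta})$ or the cohomology of the microstalk of $\mathcal P_d$ at $(\theta,p_\tau)$. In each of the two cases the following hold.*

1. *If $\tau$ is maximal, then $H(d)=0$ unless $\theta=2\pi m_\tau(d)$. In that case it is one-dimensional, in a degree independent of $d$.*
2. *If $\tau$ is a wall, then $\dim H(d)=n_\tau(d,\theta)$. There is an integer $j$ independent of $d$ such that $H(d)$ lies in degree $j$ if $k_\tau(d)>0$, and in degree $j+1$ if $k_\tau(d)<0$.*

*Proof. Floer side.* As $\kappa\to0$, every limit point of the spheres $L_d$ lies in $\mathfrak c$. Indeed, $c_a(p)>0$ at the limit forces $e^{i\theta_a}=1$. So their intersection points with $\Delta_{\tau,\theta}$ converge to its centre $x$.

If $\tau$ is maximal, then near $p_\tau$ the sphere is the sheet $\theta=2\pi m_\tau(d)$ of $\mathfrak c$, with phase $0$. This gives (1).

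If $\tau$ is a wall, write $k=k_\tau(d)$. Near $p_\tau$,
$$\nabla s_d=m_\sigma(d)+k\,h(\langle v,p\rangle/\kappa)\,v .$$
Here $h$ is a fixed function increasing from $0$ to $1$, with $h'>0$ where $0<h<1$. So near $x$ the sphere has $n_\tau(d,\theta)$ sheets, each parametrised by
$$\theta=2\pi(m_\sigma(d)+tkv),\qquad\langle v,p\rangle=\kappa\,h^{-1}(t),\qquad G=1 .$$
Each sheet converges in $C^1$ to $\mathfrak c$, so it meets the cocore exactly once, transversally.

The phase (7.2) at these points tends to $\operatorname{sign}(k)\,\pi/2$. Thus all generators have the same degree, and the differential vanishes. The two limiting phases differ by $\pi$, so the two possible degrees differ by one. In the convention of [GPS1, GPS2], where continuation elements $L^+\to L$ have degree zero, the larger phase gives the smaller degree. This gives (2).

*Sheaf side.* The microsupport of $\mathbb C_{O(\sigma,d)}$ contains $(\tilde\theta,p_\tau)$ only if $\tau\subseteq\sigma$ and $\tilde\theta$ lies in the face of $\overline{O(\sigma,d)}$ dual to $\tau$. For maximal $\tau$ this face is the vertex $2\pi m_\tau(d)$, where the microstalk has rank one. This gives (1).

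For a wall, only lifts of $\theta$ of the form $\tilde\theta=2\pi(m_\sigma(d)+sv)$ contribute. The cone $\sigma$ contributes when $s>0$, the cone $\sigma'$ when $s<k$, and $\tau$ always. By (F2b), the contribution of $\tilde\theta$ is the two-term complex
$$\mathbb C^{[s>0]}\oplus\mathbb C^{[s<k]}\longrightarrow\mathbb C .$$
Here $\mathbb C^{[\,\cdot\,]}$ is $\mathbb C$ if the condition holds and $0$ otherwise, and each nonzero summand maps isomorphically. The cohomology is a line in the lower degree if $0<s<k$, a line in the upper degree if $k<s<0$, and zero otherwise. Summing over lifts gives (2). ∎

**Lemma 7.2.** *If $L$ is any Lagrangian sphere, then $\mathcal E=\mathcal M(L)$ is supported on $\iota(S)$. It is invariant up to isomorphism under the torus of $K_S$.*

*Proof.* We use the standard rigidity argument. We have $\mathrm{Ext}^*(\mathcal E,\mathcal E)\cong H^*(L)$. So $\mathbb C[X_P]$ acts on $\mathcal E$ through a finite-dimensional quotient, and the support of $\mathcal E$ lies over a finite subset of $X_P$. The support is therefore proper, and we may regard $\mathcal E$ as an object on $K_S$.

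The complexes $R\mathrm{Hom}(\mathcal E,t^*\mathcal E)$ are the derived fibres of a perfect complex on the torus. Since $\mathrm{Ext}^1(\mathcal E,\mathcal E)=0$, the identity at $t=1$ extends to a family of morphisms $\mathcal E\to t^*\mathcal E$ for $t$ near $1$. By properness of the support, these are isomorphisms for $t$ near $1$. The torus is connected, so $t^*\mathcal E\cong\mathcal E$ for all $t$.

The only nonempty finite invariant subset of $X_P$ is its fixed point. ∎

### Proof of part 1

Let $\mathcal E=\mathcal M(L_d)$. By Lemma 7.2, $\varpi_*\mathcal E$ is a torus-invariant object of $D^b(S)$. By $(*)$, Lemma 7.1(1) and (F2c), its derived fibre at each fixed point is one-dimensional.

The locus where $\varpi_*\mathcal E$ is locally a shifted line bundle is thus open, invariant, and contains all fixed points. It is therefore all of $S$, and
$$\varpi_*\mathcal E\cong\mathcal O(D_{d'})[l]$$
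for some $d'\in\mathbb Z^A$ and $l\in\mathbb Z$. Since $\varpi$ is affine, $\mathcal E$ is a shifted sheaf. Its module structure is an element of $H^0(S,\mathcal O(-D))=0$. So $\mathcal E\cong\iota_*\mathcal O(D_{d'})[l]$.

Compare the two cases of Lemma 7.1 using $(*)$. At maximal cones we get
$$m_\sigma(d')\equiv m_\sigma(d)\pmod{\mathbb Z^n}.$$
We also find that $l$ depends only on these residues. At walls we get $n_\tau(d',\cdot)=n_\tau(d,\cdot)$, so $|k_\tau(d')|=|k_\tau(d)|$.

It remains to compare signs. Fix a wall with $k_\tau(d)\ne0$, and a generic $\theta$ with $n_\tau(d,\theta)>0$. By regularity of $\mathcal T_0$, there is $d^0\in\mathbb Z^A$ such that $c_{d^0}$ is strictly convex with integral slopes. Replace $d^0$ by a large multiple, and put $d^\pm=d\pm d^0$.

The spheres $L_{d^+}$, $L_d$, $L_{d^-}$ give the same shift $l$. Moreover $\pm k_\tau(d^\pm)>1$, so $n_\tau(d^\pm,\theta)>0$. Hence both Floer degrees $j,j+1$ of Lemma 7.1(2) occur as microstalk degrees of line bundles shifted by $l$. Such microstalks occupy only two consecutive degrees, and the lower one occurs exactly for positive winding number. These two degrees must therefore be $j$ and $j+1$. It follows that $k_\tau(d')$ and $k_\tau(d)$ have the same sign.

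So $c_{d'}-c_d$ bends along no wall and has integral slope. Thus $\mathcal O(D_{d'})\cong\mathcal O(D_d)$. After shifting the grading of $L_d$, we have $\mathcal M(L_d)=\iota_*\mathcal O(D_d)$. The normal bundle of $\iota$ is $K_S$, so
$$\mathbb D\mathcal M(L_d)=\iota_*\mathcal O(-D_d).$$

*A check on the sign.* With the opposite degree convention in Lemma 7.1, this argument would give $k_\tau(d')=-k_\tau(d)$ together with $m_\sigma(d')\equiv m_\sigma(d)$. That is impossible for $n=1$, $A=\{3,-3\}$, $d=(1,0)$, where $k_\tau(d)=1/3$. So the sign is forced.

### Proof of part 2

By Lemma 7.2, every Lagrangian sphere maps into $D^b_{\iota(S)}(X^\circ_{\mathcal T_0})$.

Conversely, a coherent sheaf supported on $\iota(S)$ has a finite filtration whose quotients are pushed forward from $S$. Every coherent sheaf on $S$ has a finite resolution by sums of line bundles $\mathcal O(-D_d)$, by Hilbert's syzygy theorem for the Cox ring. So by part 1 the images of the $L_d$ generate the whole subcategory. The statement for other $\mathcal T$ follows from (F4). ∎
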